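\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{natbib}
\let\cite=\citet

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\n}{\mathbf n}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Ex}{Example}
\newtheorem{Rem}{Remark}

\begin{document}

\title{On Ohm's law for the Lorentz gas in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the periodic Lorentz gas with spherical scatterers and finite horizon, driven by a small electric field and a Gaussian thermostat, has in every dimension a steady state which attracts almost every orbit. We also obtain Ohm's law, the Einstein relation and the Gallavotti--Cohen symmetry. The proof shows that the discontinuity set of the dynamics has strictly negative topological pressure.
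\end{abstract}

\maketitle

\section{Introduction}

The thermostatted Lorentz gas is a charged particle which moves among periodically placed convex scatterers in $\R^d$, is pushed by a constant field $E$, and is kept at unit speed by a Gaussian thermostat. When $E\neq0$ the Liouville measure is no longer invariant. This paper is about the following question: does the particle reach a steady state, and is its current proportional to the field when the field is small?

For $d=2$, a positive answer was given by \cite{CELS}. Here we give a positive answer for every $d$, and in particular in the physical dimension $d=3$.

\vspace{0.3cm}

The model goes back to \cite{MH}. The planar theory was extended to other forces by \cite{Ch01} and \cite{DZ}, and to infinite horizon by \cite{CD}. The fluctuation theorem in the plane is due to \cite{DRZ}. For $d\ge3$ there are simulations (\cite{DMR}) and results on hyperbolicity (\cite{Woj}), but to our knowledge a steady state has not been shown to exist for any table and any $E\ne0$. The planar proofs need the number of pieces into which the singularities cut a small set, the complexity, to grow more slowly than the expansion. In higher dimension the complexity can grow exponentially (\cite{BT12}), and the singularity manifolds have unbounded curvature (\cite{BCST03}). Even without a field, the theorem of \cite{BT08} on decay of correlations assumes subexponential complexity, which no table with $d\geq3$ is known to satisfy (see the preprint \citetalias{Expl}). The survey of \cite{DL} describes the thermodynamic formalism of these billiards as undeveloped.

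\vspace{0.3cm}

Our approach comes from an analogy with $g$-measures. A discontinuous $g$-function may have no stationary measure. \cite{GP}, following \cite{BPS}, proved that it has one, under a weak non-nullness assumption, when its discontinuity set has strictly negative topological pressure. This criterion weighs the cylinders which meet the discontinuities, where a complexity condition counts them. That difference is decisive for billiards. The natural weight is the inverse of the unstable Jacobian, and it vanishes at a grazing collision. At a tangency an orbit can either hit or miss the scatterer, but only one of these two continuations carries weight. We deduce that the pressure of the discontinuity set is negative whatever the complexity (Proposition \ref{pressure}). The context tree which Gallo and Paccaut build around the discontinuities then provides renewal times. Theorem \ref{existence} gives the steady state, Theorem \ref{ohm} gives Ohm's law and the fluctuation symmetry, and Corollary \ref{singular} states that the steady state is singular.

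\vspace{0.3cm}

Several other ideas are borrowed. The description of the motion by a conformal metric is due to \cite{DM} and \cite{Woj}. Minimising length along a prescribed sequence of convex bodies is the method of \cite{BFK}. In the plane, the strong expansion at grazing collisions is used to control weighted sums by \cite{BD}, among others. Cutting words into a prefix, a core and a suffix in order to build a tower in the sense of \cite{Y98} follows \cite{Cl}. The passage from the fluctuation symmetry to linear response is that of \cite{Gal}.

\section{Notations, definitions and main results}

Let $d\ge2$. We are given a family of pairwise disjoint compact convex bodies in $\R^d$, the \emph{scatterers}, which is invariant under $\Z^d$ and finite modulo $\Z^d$. At a boundary point $q$, we write $\n(q)$ for the outward unit normal and $K(q)$ for the second fundamental form. Outside the scatterers the particle follows
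\begin{equation}\label{motion}
\dot q=v,\qquad \dot v=E-\la E,v\ra v,\qquad |v|=1,
\end{equation}
and it is reflected specularly at their boundaries. Let $M$ be the set of pairs $(q,v)$ with $q$ a boundary point, $|v|=1$ and $\la v,\n(q)\ra\ge0$, taken modulo $\Z^d$. The collision map $T_E$ sends the state just after a collision to the state just after the next one. Let $\mu$ be the probability measure on $M$ proportional to $\la v,\n(q)\ra\,dq\,dv$. It is invariant under $T_0$. We denote by $q(t)\in\R^d$ the position at time $t$, by $q_n\in\R^d$ the position of the $n$-th collision, and by $\tau$ the duration of a flight. An orbit is \emph{regular} if it is never tangent to a scatterer.

\begin{Def}
A \emph{steady state} is a $T_E$-invariant probability measure $\nu$, carried by regular orbits, such that $\frac1n\sum_{j<n}\delta_{T_E^jx}\to\nu$ weakly for $\mu$-almost every $x$.
\end{Def}

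There is at most one steady state. Our hypotheses concern only the table without field.
\begin{itemize}
\item[{\bf (H1)}] The boundaries are $C^3$ and $K$ is positive definite.
\item[{\bf (H2)}] Every straight line meets the interior of some scatterer.
\item[{\bf (H3)}] For $E=0$, the collision map of the table $\R^d/2\Z^d$ is mixing with respect to its Liouville measure.
\end{itemize}

\begin{Ex}\label{balls}
A dispersing billiard on a flat torus whose scatterers are disjoint and bounded by algebraic hypersurfaces is ergodic and K-mixing (\cite{SC}, \cite{BCST02}; see also \cite{Sz}). Hence for disjoint balls, which form the classical Lorentz gas, {\bf (H1)} and {\bf (H3)} are automatic and the only assumption is the finite horizon {\bf (H2)}. An explicit configuration in $\R^3$, with $38$ balls per cell, is given by \cite{Es}.
\end{Ex}

\begin{Theo}\label{existence}
Assume {\bf (H1)}, {\bf (H2)} and {\bf (H3)}. There is $E_0>0$ such that, for $|E|\le E_0$,
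\begin{enumerate}
\item[(a)] $T_E$ has a steady state $\nu_E$;
\item[(b)] $(T_E,\nu_E)$ has exponential decay of correlations for H\"older functions on $M$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(c)] $\nu_E\to\mu$ weakly and $\nu_E(\tau)\to\bar\tau$ as $E\to0$, where $\bar\tau$ is the mean flight time without field.
\end{enumerate}
\end{Theo}

The next result describes the current in this steady state.

\begin{Theo}\label{ohm}
Assume {\bf (H1)}, {\bf (H2)} and {\bf (H3)}. There are $E_0,s_0>0$ such that the following holds for $|E|\le E_0$.
\begin{enumerate}
\item[(a)] For $s\in\R^d$ with $|s|<s_0$, the limit
\[
e_E(s)=\lim_{n\to\infty}\frac1n\log\int e^{\la s,q_n-q_0\ra}\,d\mu
\]
exists. It is real analytic in $s$, and $e_E(s)=e_E(-s-(d-1)E)$ whenever both sides are defined.
\item[(b)] For Lebesgue almost every initial condition, $q(t)/t$ converges to a constant vector $J(E)$, and
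\[
J(E)=(d-1)\,D\,E+o(|E|)\qqu\text{as }E\to0 .
\]
Here $D$ is the diffusion matrix of the gas without field: for $E=0$, under the Liouville measure, $(q(t)-q(0))/\sqrt t$ converges in law to a centred Gaussian vector of covariance $2D$. The matrix $D$ is positive definite.
\end{enumerate}
\end{Theo}

\begin{Rem}
The temperature of the thermostat is defined by $(d-1)k_BT=|v|^2=1$. So (b) is Ohm's law, with the conductivity $D/k_BT$ predicted by the Einstein relation. For $d=2$ it is the formula of \cite{CELS}. Statement (a) is the symmetry of \cite{GC} near $s=0$.
\end{Rem}

\begin{Cor}\label{singular}
For all sufficiently small $E\ne0$, we have $\la E,J(E)\ra>0$, and $\nu_E$ is singular with respect to $\mu$.
\end{Cor}

\section{Proof of Theorem \ref{existence}}

We first compare orbits which visit the same scatterers, and attach a weight to each of them. We then show that the whole system has pressure at most $0$, and that the discontinuity set has negative pressure. This allows us to cut almost every orbit into blocks which can be concatenated freely. The steady state is obtained from a Gibbs measure on sequences of blocks.

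Throughout, $|E|\le E_0$, and $E_0$ is decreased finitely many times. The positive constants $C$ and $\gamma$ may change from line to line. They do not depend on $E$, nor on the lengths of the orbits. We write $a\asymp b$ for $C^{-1}b\le a\le Cb$.

\medskip

The solutions of \eqref{motion} are the geodesics of the metric $\la\cdot,\cdot\ra_E=e^{2\la E,q\ra}\la\cdot,\cdot\ra$, run at unit Euclidean speed. This metric is conformal, so it has the same reflection law. For Euclidean orthonormal vectors $v,\xi$, the sectional curvature of their plane is
\[
-e^{-2\la E,q\ra}\big(|E|^2-\la E,v\ra^2-\la E,\xi\ra^2\big)\le0 .
\]
The Riemannian billiard in $\R^d$ preserves $e^{(d-1)\la E,q\ra}\mu$. Hence the Jacobian of $T_E^n$ with respect to $\mu$ is
\begin{equation}\label{jac}
e^{-(d-1)\la E,q_n-q_0\ra}.
\end{equation}
In particular almost every orbit is regular. On a ball of fixed radius the metric is, up to a constant factor, $O(|E|)$-close to the Euclidean one together with its derivatives.

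By {\bf (H2)} and compactness, there is $\ell$ such that every segment of length $\ell$ enters some scatterer to a definite depth. So flights have length at most $\ell$. A \emph{word} of length $n$ is a sequence $O_0\ldots O_n$ of scatterers, modulo $\Z^d$, in which consecutive terms are distinct and at distance at most $\ell$. There are at most $C^{n+1}$ such words. We shall index words by arbitrary intervals of $\Z$, and write $w[a,b]$ for a subword.

Let $\Lambda=\ell+1+2\max\operatorname{diam}O$. Two points $q,q'$ with $|q-q'|\le\Lambda$ are joined by a unique geodesic of Euclidean length at most $2\Lambda$, which we call an \emph{arc}. It depends smoothly on $(q,q',E)$. Its affine parametrisation $\sigma$ on $[0,1]$ satisfies $\dot\sigma(0)=q'-q+O(|E||q'-q|^2)$. By {\bf (H1)}, for any scatterer $O$,
\begin{equation}\label{convex}
\la\dot\sigma(0),\n(q)\ra\le-C^{-1}|q'-q|^2\qquad\text{if }q\in\partial O,\ q'\in O .
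\end{equation}
Thus an arc which leaves a scatterer does not come back to it.

\begin{Def}
A \emph{chain} with word $O_0\ldots O_n$ is a sequence of points $q_j\in O_j$, joined by arcs, with the following property. Let $v_j^-$ and $v_j^+$ be the Euclidean unit velocities with which the arcs reach and leave $q_j$. For $0<j<n$, either $v_j^+=v_j^-$, or $q_j\in\partial O_j$ and $v_j^+-v_j^-$ is a positive multiple of $\n(q_j)$. A chain is a \emph{trajectory} if its arcs meet the interior of no scatterer.
\end{Def}

Chains may pass through scatterers. For every word and every choice of $q_0\in O_0$ and $q_n\in O_n$ there is a chain. Indeed, minimise the total Riemannian length over $O_1\times\dots\times O_{n-1}$; the first order condition is the definition above. For a given word, the pairs ($E$, chain) and the pairs ($E$, trajectory) form compact sets.

Put $c_j=\frac12|v_j^+-v_j^-|$ for $0<j<n$. If the ends lie on the boundaries, put $c_0=\la v_0^+,\n(q_0)\ra$ and $c_n=-\la v_n^-,\n(q_n)\ra$. On a trajectory, $c_j$ is the cosine of the angle of collision. A chain is \emph{transversal} if all the $c_j$ are defined and positive. It is then determined by its word and by any one of its \emph{states} $(q_k,v_k^+)$, and nearby states give transversal chains with the same word.

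The \emph{clearance} $\rho_j$ is the minimum of $c_j$, $c_{j+1}$ and the distance from the arc $q_jq_{j+1}$ to the scatterers other than $O_j,O_{j+1}$. By \eqref{convex}, a chain whose clearances are all positive is a regular trajectory. Finally there are $N_0$ and $c_*>0$ such that
\begin{equation}\label{window}
\text{any $N_0$ consecutive collisions of a trajectory include one with $c_j\ge c_*$.}
\end{equation}
Otherwise a trajectory would stay close to a segment of length $\ell$, and would enter a scatterer.

For two chains $x,y$ with the same word, primes refer to $y$. We set
\[
\delta_j=|q_j-q_j'|+|v_j^+-v_j'^+|+|v_j^--v_j'^-|,\qquad j^*=\min(j,n-j),
\]
omitting the undefined term of $\delta_j$ at each end.

\begin{Lem}\label{compare}
There is $\theta<1$ such that, for a trajectory $x$ and a chain $y$ with the same word of length $n$,
\[
c_j\,\delta_j^2\le C\,\Delta\,\theta^{j^*}\quad(0\le j\le n),\qquad\text{where }\Delta=|q_0-q_0'|+|q_n-q_n'| .
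\]
\end{Lem}

\begin{proof}
Let $\sigma_j$ be the arc from $q_j$ to $q_j'$, parametrised affinely on $[0,1]$, and let $\Pi_j$ be the parallel transport along it. Let $V_j^\pm,V_j'^\pm$ be the velocities normalised for the Riemannian metric. Put $a_j=e^{\la E,q_j\ra}$, $h_j=|q_j-q_j'|$, $k_j^\pm=|V_j'^\pm-\Pi_jV_j^\pm|_E$ and
\[
Q_j^\pm=\la\dot\sigma_j(1),V_j'^\pm\ra_E-\la\dot\sigma_j(0),V_j^\pm\ra_E .
\]
Then $|Q_j^\pm|\le Ca_jh_jk_j^\pm$. The definition of a chain and \eqref{convex}, applied at both ends of $\sigma_j$, give
\begin{equation}\label{Q1}
Q_j^+-Q_j^-\ge C^{-1}a_jc_jh_j^2\qquad(0<j<n).
\end{equation}

Let $L(s)$ be the Riemannian length of the arc from $\sigma_j(s)$ to $\sigma_{j+1}(s)$, so that $L(s)\asymp a_j$. By the first variation formula, $Q_{j+1}^--Q_j^+=L'(1)-L'(0)$. Let $Y$ be the normal part of the Jacobi field of this variation. In terms of arclength, $Y''=\mathcal KY$ with $0\le\mathcal K\le Ca_j^{-2}$. Since $\sigma_j$ and $\sigma_{j+1}$ are geodesics, the second variation formula reads $L''(s)=\int(|Y'|_E^2+\la\mathcal KY,Y\ra_E)$. As $|\mathcal KY|_E^2\le Ca_j^{-2}\la\mathcal KY,Y\ra_E$, we get
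\[
\sup|Y'|_E\le\frac1{L(s)}\int|Y'|_E+\int|\mathcal KY|_E\le C\big(L''(s)/a_j\big)^{1/2}.
\]
At the two ends of the arc, $Y'$ is the covariant derivative in $s$ of its unit velocity. Integrating in $s$ gives
\begin{equation}\label{Q2}
Q_{j+1}^--Q_j^+\ge C^{-1}a_j\big((k_j^+)^2+(k_{j+1}^-)^2\big).
\end{equation}

Thus $Q_0^+\le Q_1^-\le Q_1^+\le\dots\le Q_n^-$. If $j+N_0<n$, choose $i\in(j,j+N_0]$ with $c_i\ge c_*$. Then
\[
Q_j^+\le Q_i^+\le Ca_i\big(h_i^2+(k_i^+)^2\big)\le C(Q_{i+1}^--Q_i^-)\le C(Q_{j+N_0+1}^--Q_j^+).
\]
So positive values of $Q$ grow exponentially up to $Q_n^-\le Ca_n\Delta$. Hence $Q_j^\pm\le C\lambda^{j-n}a_n\Delta$ for some $\lambda>1$ independent of $E$. Reversing time gives $Q_j^\pm\ge-C\lambda^{-j}a_0\Delta$. Since $a_i/a_j\le e^{C|E||i-j|}$, for small $E_0$ we obtain $|Q_j^\pm|\le Ca_j\Delta\theta^{j^*}$. The lemma follows from \eqref{Q1}, \eqref{Q2} and $|v_j^\pm-v_j'^\pm|\le k_j^\pm+Ch_j$.
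\end{proof}

We now define the weights. Along a transversal chain, describe a normal Jacobi field by its value $\xi\in v^\perp$ and by $\zeta\in v^\perp$, its covariant derivative multiplied by $e^{\la E,q\ra}$. Identify $(v_j^-)^\perp$ with $(v_j^+)^\perp$ by the reflection. By the usual mirror formula, a collision keeps $\xi$ and replaces $\zeta$ by $\zeta+\Theta_j\xi$, where
\[
\Theta_j=2c_j\,\pi_j^*\big(K(q_j)+\la E,\n(q_j)\ra\big)\pi_j
\]
and $\pi_j$ is the projection onto the tangent space of $\partial O_j$ along the velocity. The eigenvalues of $\pi_j^*\pi_j$ are $c_j^{-2},1,\dots,1$. Hence $\Theta_j\ge C^{-1}c_j$ and $\det(I+\Theta_j)\asymp1/c_j$.

Along the arc $q_jq_{j+1}$ we have
\[
\zeta_j^+=-P_j\xi_j+S_j\xi_{j+1},\qquad \zeta_{j+1}^-=-\tilde S_j\xi_j+\tilde P_j\xi_{j+1}.
\]
These four operators depend smoothly on $(q_j,q_{j+1},E)$ and equal $|q_{j+1}-q_j|^{-1}I$ for $E=0$. The operators $P_j,\tilde P_j$ are symmetric. A front $\zeta^-_j=B_j\xi_j$, with $B_j$ symmetric and nonnegative, evolves by
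\begin{equation}\label{riccati}
B_{j+1}=\tilde P_j-\tilde S_j(B_j+\Theta_j+P_j)^{-1}S_j .
\end{equation}
The curvature is nonpositive, so $\la\xi,\zeta\ra$ stays nonnegative, and $0\le B_{j+1}\le C$. The map $\xi_j\mapsto\xi_{j+1}$ has Jacobian $e^{-\varphi_j}$, where
\[
\varphi_j=\log|\det S_j|-\log\det(B_j+\Theta_j+P_j),\qquad e^{\varphi_j}\asymp c_j .
\]
The \emph{weight} of a trajectory of length $n$ is $g(x)=\exp\sum_{j<n}\varphi_j$, computed from $B_0=0$. We set $g(x)=0$ if $c_j=0$ for some $j<n$. For a given word, $g$ is jointly continuous in $x$ and $E$.

\begin{Lem}\label{distortion}
Let $x$ be a transversal trajectory and $y$ a transversal chain with the same word, and let $0<\eta_j\le\min(c_j,c_j')$. Start \eqref{riccati} along $x$ and $y$ from any $0\le B_0,B_0'\le C$. Then, after increasing $\theta<1$ if necessary,
\[
|\varphi_j-\varphi_j'|\le C\theta^j+C\sum_{i\le j+1}\theta^{j-i}\eta_i^{-2}\delta_i .
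\]
\end{Lem}

\begin{proof}
Use orthonormal frames along $x$ and $y$ which are $C\delta_j$-close. The matrices $P_j,\tilde P_j,S_j,\tilde S_j$ of the two chains differ by at most $C(\delta_j+\delta_{j+1})$, and the matrices $\Theta_j$ by at most $C\eta_j^{-2}\delta_j$. For $B,B'\ge0$, the map $F(B)=\tilde P_j-\tilde S_j(B+P_j)^{-1}S_j$ of $x$ satisfies
\[
F(B)-F(B')=\tilde S_j(B+P_j)^{-1}(B-B')(B'+P_j)^{-1}S_j .
\]
Take $B=B_j+\Theta_j$ and $B'=B_j'+\Theta_j'$. We obtain
\[
\|B_{j+1}-B_{j+1}'\|\le\lambda_j\|B_j-B_j'\|+C\eta_j^{-2}\delta_j+C\delta_{j+1},
\]
where $\lambda_j\le1+C|E|$ always, and $\lambda_j\le1-C^{-1}$ when $c_j\ge c_*$. By \eqref{window}, a product of $k$ consecutive $\lambda_j$ is at most $C\theta^k$. It remains to iterate, and to use that $\log\det$ is Lipschitz on symmetric matrices bounded below by $C^{-1}$.
\end{proof}

Taking $y=x$, in which case $c_n$ plays no role, gives for every trajectory
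\begin{equation}\label{mult}
g(x)\asymp g(x[0,k])\,g(x[k,n]).
\end{equation}
For a set $X$ of trajectories of length $n$, let
\[
Z(X)=\sum_{w}\ \sup\{g(x):x\in X\text{ has word }w\},\qquad\sup\emptyset=0 .
\]
We write $Z_n$ when $X$ consists of all trajectories of length $n$. A set of words stands for the set of its trajectories; for such a set, $Z$ is upper semicontinuous in $E$. By \eqref{mult}, cutting trajectories into pieces bounds $Z$ by the product of the sums for the pieces, at the cost of a factor $C$ for each cut.

Near a transversal chain, $(q_0,q_n)$ are coordinates for the initial state. Varying $v_0^+$ with $q_0$ fixed gives $\xi_1=S_0^{-1}\zeta_0^+$ and $B_1=\tilde P_0$. So in these coordinates $\mu$ has density proportional to
\begin{equation}\label{density}
c_0\,c_n\,|\det S_0|\exp\sum_{j=1}^{n-1}\varphi_j,\qquad\text{computed from }B_1=\tilde P_0 .
\end{equation}
On a trajectory this is at most $Cg(x)$, by Lemma \ref{distortion}. By Lemma \ref{compare} with $\Delta=0$, a regular trajectory is determined by its word and its ends. Writing $\mu(X)$ for the measure of the set of initial states of $X$, we conclude that
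\begin{equation}\label{upper}
\mu(X)\le CZ(X).
\end{equation}

The next lemma gives a converse. From now on $\beta=\theta^{1/8}$ and $b=16(d-1)+1$.

\begin{Lem}\label{tube}
There is $\eta_0>0$ with the following property. Let $0<\eta\le\eta_0$, and let $x$ be a trajectory of length $n\ge1$ with $c_j\ge\eta_j:=\eta\beta^{j^*}$ for $0\le j\le n$. Let $U(x)$ be the set of chains with the same word whose ends lie on the boundaries, at distance less than $\eta^8$ from the ends of $x$. For $k<n$, let $U_k(x)\subset M$ be the set of their $k$-th states. Then:
\begin{enumerate}
\item[(i)] every $y\in U(x)$ satisfies $\delta_j\le\eta_j^3$ and $c_j'\ge c_j/2$;
\item[(ii)] $\mu(U_k(x))\ge C^{-1}e^{-C|E|k}\eta^b g(x)$;
\item[(iii)] for fixed $n,\eta,k$, trajectories with different words have disjoint sets $U_k$.
\end{enumerate}
\end{Lem}

\begin{proof}
Lemma \ref{compare} gives $\delta_j\le C\eta_j^{7/2}$, which implies (i). In particular $\sum\eta_j^{-2}\delta_j\le C$. By Lemma \ref{distortion}, the density \eqref{density} is at least $C^{-1}\eta g(x)$ on $U(x)$. The set $U_0(x)$ is open, and every permitted pair of ends is attained by a chain. The area formula gives (ii) for $k=0$. The general case follows from \eqref{jac}, which holds along transversal chains because it is local.

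For (iii), suppose that $y\in U(x)$ and $\tilde y\in U(\tilde x)$ have the same $k$-th state. Reversing time if necessary, their words agree from $k$ to some $j\ge k$ and differ at $j+1$. Then $y$ and $\tilde y$ leave the same point of $O_j$ along the same geodesic. Say that it reaches $O_{j+1}$, the next scatterer of $y$, before the next scatterer of $\tilde y$. It enters $O_{j+1}$ with cosine at least $\eta_{j+1}/2$, so the arc of $\tilde y$ reaches depth $C^{-1}\eta_{j+1}^2$ in $O_{j+1}$. The arc of $\tilde x$ lies within $C\eta_{j+1}^3$ of it, and therefore meets the interior of $O_{j+1}$. This is impossible for a trajectory.
\end{proof}

\begin{Def}
A word of length $2r$, $r\ge2$, is \emph{safe} if every chain with this word has $\rho_r>\beta^r$. A \emph{window} of a word is a subword $w[j-r,j+r]$ with $r\ge2$; it has centre $j$ and radius $r$.
\end{Def}

Extending a safe word equally on both sides gives a safe word. By compactness, a word which is safe for $E=0$ is safe for all sufficiently small $E$. A trajectory with $\rho_j=0$ has no safe window centred at $j$. So the unsafe words form a tree which contains the discontinuity set, and the minimal safe words play the part of the finite contexts in the skeleton of \cite{GP}. Part (ii) below is the analogue of their pressure hypothesis.

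\begin{Prop}\label{pressure}
\emph{(i)} For every $\varepsilon>0$, $Z_n\le C_\varepsilon e^{\varepsilon n}$.

\emph{(ii)} The set of unsafe words of length $2r$ has $Z\le Ce^{-\gamma r}$.
\end{Prop}

\begin{proof}
(i) By Lemma \ref{tube} with $k=0$, for $\eta\le\eta_0$ and any length,
\begin{equation}\label{poly}
Z(\{x:c_j\ge\eta\text{ for all }j\})\le C\eta^{-b}.
\end{equation}
There are at most $C^{n+1}$ words, and $g\le\prod_{j<n}Cc_j$. So if $A$ is a large constant, the trajectories with $\sum_{j<n}\log(1/c_j)>An$ contribute at most $C$.

For any other trajectory, the numbers $n_k=\#\{j<n:c_j<e^{-k}\}$ satisfy $\sum_{k\ge1}n_k\le An$. Fix $\varepsilon<1/2$ and $k_0\ge1$ with $e^{-k_0}\le\eta_0$. Choose $k_1$ with $\sum_{k=k_0}^{k_1}\varepsilon/k>A$. Then $n_k\le\varepsilon n/k$ for some $k\in[k_0,k_1]$. Remove the last arc and the arcs adjacent to these $n_k$ collisions. At most $n_k+1$ pieces remain, and \eqref{poly} applies to each of them with $\eta=e^{-k}$. Summing over $k$ and over the positions of the $n_k$ collisions,
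\[
Z_n\le C+\sum_{k=k_0}^{k_1}e^{H(\varepsilon)n}(Ce^{bk})^{\varepsilon n/k+1}\le C_\varepsilon e^{(H(\varepsilon)+C\varepsilon)n},
\]
where $H$ is the binary entropy function. This proves (i).

(ii) We may take $r$ large. Suppose that a trajectory of length $2r$ has $\rho_r>2\beta^r$. By Lemma \ref{compare}, every chain with the same word has $\delta_r+\delta_{r+1}\le C\beta^{3r}$, so the word is safe. It therefore suffices to bound $Z(\{\rho_r\le2\beta^r\})$.

Put $\eta=\beta^{r/4b}$. By (i), the trajectories with $c_j<\eta$ for some $j<2r$ contribute at most $C_\varepsilon r\eta e^{2\varepsilon r}$. This is exponentially small for a suitable $\varepsilon$.

From each remaining trajectory remove the last arc, at the cost of a factor $C$, and apply Lemma \ref{tube} with $k=r$. As $\eta>2\beta^r$, the arc $q_rq_{r+1}$ passes within $2\beta^r$ of a third scatterer $O$ without entering it. So for $y\in U(x)$ the arc $q_r'q_{r+1}'$ passes within $3\beta^r$ of $O$ and does not reach depth $\beta^r$ in it. In normal coordinates centred at $q_r'$, this arc is a segment and $O$ is still convex. Both ends of the segment are at a definite distance from $O$. By convexity, its direction lies within $C\beta^r$ of the boundary of the convex cone subtended by $O$. Such directions have measure at most $C\beta^r$, and there are boundedly many choices of $O$.

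Thus all the sets $U_r(x)$ lie in one subset of $M$ of measure at most $C\beta^r$. By Lemma \ref{tube}(ii) and (iii), the remaining contribution is at most $Ce^{C|E|r}\eta^{-b}\beta^r$. This is at most $C\beta^{r/2}$ when $E_0$ is small.
\end{proof}

\begin{Lem}\label{cover}
For every $p>0$ there is $L(p)$ with the following property. The words of length $n$ in which the unsafe windows of radius at least $L(p)$ cover at least $pn$ indices have $Z\le C_pe^{-\gamma_pn}$.
\end{Lem}

\begin{proof}
Write $L=L(p)$. By the Vitali covering lemma, such a word has disjoint unsafe windows with radii $r_i\ge L$ and $\sum r_i\ge pn/9$. There are at most $n/2L$ of them. Cut at their ends, and apply Proposition \ref{pressure}(ii) to the windows and (i) to the gaps. For given positions of the windows, the contribution is at most $(CC_\varepsilon)^{n/L+1}e^{\varepsilon n-\gamma pn/9}$. Take $\varepsilon=\gamma p/30$. The number of choices of positions has an exponential growth rate which tends to $0$ as $L\to\infty$. A large $L$ therefore works.
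\end{proof}

We can now cut the orbits. Fix an integer $N\ge L(1/2)$, large enough for the two uses below; constants may depend on $N$ from now on. Let $\U$ be a set of words of length $2N$. An index $t$ is a \emph{$\U$-time} of a finite or infinite word $w$ if $w[t-N,t+N]$ is defined and belongs to $\U$, and every window of $w$ containing $[t-N,t+N]$ is safe. Let
\begin{itemize}
\item $\W_n$ be the set of words on $[-N,n+N]$ for which $0$ and $n$ are $\U$-times;
\item $\B_n$ be the set of words on $[0,n]$ with no $\U$-time in $(N,n-N)$.
\end{itemize}
We shall use two facts.

\smallskip
\noindent{\bf (F1)} If $t$ is a $\U$-time, deleting the part of $w$ beyond $t+N$ does not change the $\U$-times $t'\le t$. Indeed, a window which contains $[t'-N,t'+N]$ and goes beyond $t+N$ contains $[t-N,t+N]$, so it is safe. The symmetric statement also holds.

\smallskip
\noindent{\bf (F2)} If $w\in\W_n$ and $0\le j\le n$, the window with centre $j$ and radius $N+j^*$ is safe. So every chain with word $w$ has $\rho_j>\beta^{N+j^*}$.
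\smallskip

For $w\in\W_n$, let $g(w)$ be the supremum of $g(x[0,n])$ over the trajectories $x$ with word $w$. For a word on $[0,n]$ or in $\W_n$, let $\kappa(w)$ be the vector from the barycentre of $O_0$ to that of $O_n$. Let $Z(Y,s)$ be the sum $Z(Y)$ in which the term of each word $w$ is multiplied by $e^{\la s,\kappa(w)\ra}$.

\begin{Lem}\label{core}
\emph{(i)} Let $w\in\W_n$, $n\ge1$. Any two trajectories $x,y$ with word $w$ satisfy $\delta_j\le C\beta^{3j^*}$ for $0\le j\le n$, and $g(x[0,n])\asymp g(w)\le C\mu(w[0,n])$.

\emph{(ii)} Suppose that $Z(\B_n)$ decays exponentially, uniformly in $E$. Then for every set $Y$ of words of length $n$ and all small $s\in\R^d$,
\[
Z(Y,s)\le Ce^{-\gamma n}+C\sum_{a,a'\ge N}e^{-\gamma(a+a')}\sum_{w'}g(w')e^{\la s,\kappa(w')\ra}.
\]
The last sum is over the $w'\in\W_{n-a-a'}$, with $n-a-a'\geq 2N$, which are equal to $w[a-N,n-a'+N]$ for some $w\in Y$.
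\end{Lem}

\begin{proof}
(i) The bound on $\delta_j$ and the comparison of weights follow from {\bf (F2)} and Lemmas \ref{compare} and \ref{distortion}. Apply Lemma \ref{tube} to $x[0,n]$ with $\eta=\beta^N$. If $N$ is large, the chains of $U(x[0,n])$ have positive clearances, so they are trajectories. Lemma \ref{tube}(ii) then gives the last inequality.

(ii) Consider first the trajectories which do not have two $\U$-times at distance at least $2N$. By {\bf (F1)}, each has an initial or final piece in some $\B_k$ with $k\ge n/2$. By Proposition \ref{pressure}(i), their contribution is exponentially small.

For any other trajectory $x$, let $a$ and $n-a'$ be its first and last $\U$-times. By {\bf (F1)}, the pieces $x[0,a+N]$ and $x[n-a'-N,n]$ have their words in $\B_{a+N}$ and $\B_{a'+N}$. The word $w'$ of $x[a-N,n-a'+N]$ lies in $\W_{n-a-a'}$. By {\bf (F2)}, $c_j>\beta^{2N}$ on $[a,a+N]$ and on $[n-a'-N,n-a']$. Hence
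\[
g(x)\le C\,g(x[0,a+N])\,g(w')\,g(x[n-a'-N,n]).
\]
Now sum over the three pieces. For small $s$, the factors $e^{C|s|(a+a')}$ and $e^{C|s|n}$ are absorbed by decreasing $\gamma$.
\end{proof}

For a set $A$ of words of equal length, write $\mu_0(A)$ for $\mu(A)$ when $E=0$. The next proposition transfers the ergodicity of $T_0$ to small fields.

\begin{Prop}\label{deviation}
We have $Z_n\le C$. Moreover, let $A$ be a set of words of equal length, and let $0\le p<\mu_0(A)$. For all sufficiently small $E$, the words of length $n$ with at most $pn$ occurrences of elements of $A$ have $Z\le Ce^{-\gamma n}$. Here $C$, $\gamma$ and the bound on $|E|$ depend on $A$ and $p$.
\end{Prop}

\begin{proof}
Take for $\U$ the set of all words of length $2N$. In a word of $\B_n$, every index in $(N,n-N)$ is covered by an unsafe window of radius at least $N$. By Lemma \ref{cover}, Lemma \ref{core}(ii) applies. By Lemma \ref{core}(i), its inner sum for $s=0$ is at most $C$ times the measure of the set of words $w[a,n-a']$, $w\in Y$. In particular $Z_n\le C$.

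Let $p<p'<\mu_0(A)$, and let $Y_n$ be the set of words of length $n$ with at most $p'n$ occurrences. Take $E=0$. For fixed $a,a'$, the inner sum for $Y_n$ tends to $0$ by the ergodic theorem and {\bf (H3)}. By dominated convergence, $Z(Y_n)\to0$.

Given $\varepsilon\in(0,1)$, fix $n_1$ such that $Z(Y_{n_1})<\varepsilon$ for $E=0$. By upper semicontinuity this remains true for small $E$. Cut a word with at most $pn$ occurrences into $k=\lfloor n/n_1\rfloor$ pieces of length $n_1$ and a remainder. At least $(1-p/p')k-1$ of the pieces lie in $Y_{n_1}$. The sum to be estimated is therefore at most $C^{k+1}\varepsilon^{(1-p/p')k-1}$. Here $C$ does not depend on $n_1$, because the $Z_n$ are bounded. A small $\varepsilon$ concludes the proof.
\end{proof}

Let $E=0$, so that $\mu$ is invariant. By \eqref{upper} and Proposition \ref{pressure}(ii), the probability that the two-sided word of a point has an unsafe window containing $[-N,N]$ is at most $C\sum_{r\ge N}re^{-\gamma r}$. This $C$ does not depend on $N$, so the bound is less than $1$ for large $N$. Hence there is a word $u$ of length $2N$ such that the set $\Gamma$ of points for which $0$ is a $\{u\}$-time has measure $2p_0>0$. From now on $\U=\{u\}$, for all $E$, and $\U$-times are called \emph{renewal times}.

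\begin{Prop}\label{renewal}
For $E_0$ small enough, $Z(\B_n)\le Ce^{-\gamma n}$.
\end{Prop}

\begin{proof}
Let $L=\max(L(p_0),N+1)$. Let $A$ be the set of words on $[-2L,2L]$ which equal $u$ on $[-N,N]$, and in which all windows of radius less than $L$ containing $[-N,N]$ are safe for $E=0$. Then $\mu_0(A)\ge2p_0$. These finitely many windows remain safe for small $E$.

In a word of $\B_n$, the centre of an occurrence of $A$ is not a renewal time. So it is covered by an unsafe window of radius at least $L$. Either these windows cover at least $p_0n$ indices, and Lemma \ref{cover} applies, or there are at most $p_0n$ occurrences of $A$, and Proposition \ref{deviation} applies.
\end{proof}

For $w\in\W_n$ write $|w|=n$. Given also $w'\in\W_k$, let $ww'$ be the word obtained by superposing the final $u$ of $w$ on the initial $u$ of $w'$. Then $0$, $n$ and $n+k$ are renewal times of $ww'$. Indeed, any window to be tested is a symmetric extension of a safe window given by {\bf (F2)} in $w$ or in $w'$. Let $\A$ be the set of words of $\bigcup_{n\ge1}\W_n$ whose only renewal times are $0$ and $n$. By {\bf (F1)}, every word of $\bigcup_{n\ge1}\W_n$ is a product of elements of $\A$ in exactly one way.

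Each $\omega\in\A^{\Z}$ defines a two-sided word, with $\omega_0$ starting at index $0$. By compactness this word has a chain. By {\bf (F2)} the chain is a regular trajectory $x(\omega)$, and by Lemma \ref{compare} it is unique. Its cosines exceed $\beta^{2N}$ within distance $N$ of a renewal time. So for $\omega_0=w$ we have $g(w)\le Cg(x(\omega)[-N,|w|+N])$, and Proposition \ref{renewal} gives
\begin{equation}\label{tail}
\sum_{w\in\A,\,|w|=n}g(w)\le Ce^{-\gamma n}.
\end{equation}

Along $x(\omega)$, define $\varphi_j$ by starting \eqref{riccati} at an index which tends to $-\infty$. The limit exists by Lemma \ref{distortion}. Put $\hat\Phi(\omega)=\sum_{0\le j<|\omega_0|}\varphi_j$. Suppose that $\omega_i=\omega_i'$ for $|i|\le k$, and let $a\le-k$ and $a'\ge|\omega_0|+k$ be the outer renewal times of this common part. Lemmas \ref{distortion} and \ref{core}(i) give $|\varphi_j-\varphi_j'|\le C\beta^{\min(j-a,a'-j)}$. Hence $|\hat\Phi(\omega)-\hat\Phi(\omega')|\le C\beta^k$.

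We apply Sinai's usual reduction. Let $\omega^\circ$ be $\omega$ with all letters of negative index replaced by one fixed letter, let $\varsigma$ be the shift, and let $\chi(\omega)=\sum_{i\ge0}(\hat\Phi(\varsigma^i\omega)-\hat\Phi(\varsigma^i\omega^\circ))$. Then $|\chi|\le C$. The function $\Phi=\hat\Phi-\chi+\chi\circ\varsigma$ depends only on $(\omega_i)_{i\ge0}$, and varies by at most $C\beta^{k/2}$ on cylinders of length $k\ge1$. Moreover
\begin{equation}\label{gibbs}
\exp\sum_{i<k}\Phi(\varsigma^i\omega)\asymp g(\omega_0\cdots\omega_{k-1}),\qquad g(ww')\asymp g(w)g(w').
\end{equation}
We use the following standard result on full shifts with countable alphabet.

\begin{Prop}[\cite{MU}, \cite{Sa}; \cite{KKM} for the uniformity of the gap]\label{quoted}
Let $\Psi$ be a function on $\A^{\mathbb N}$ which varies by at most $C_0\vartheta^k$ on cylinders of length $k\ge1$, where $\vartheta<1$. Assume $\sum_{w\in\A}\sup_{[w]}e^\Psi<\infty$. Then there are a real number $P(\Psi)$ and an ergodic invariant probability measure giving the cylinder $[\omega_0\ldots\omega_{k-1}]$ a mass comparable to $\exp(\sum_{i<k}\Psi(\varsigma^i\omega)-kP(\Psi))$. Its transfer operator has a spectral gap on $\vartheta$-H\"older functions. The comparison constants and the constants of the gap depend only on $C_0$ and $\vartheta$.
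\end{Prop}

Define
\[
W_n(s)=\sum_{w\in\W_n}g(w)e^{\la s,\kappa(w)\ra},\qquad M_n(s)=\int e^{\la s,q_n-q_0\ra}d\mu,
\]
and let $Z_n(s)$ be $Z(Y,s)$ with $Y$ the set of all words of length $n$. For small $s$, Lemma \ref{core}, Proposition \ref{renewal} and \eqref{upper} give
\begin{equation}\label{sandwich}
C^{-1}W_n(s)\le M_n(s)\le CZ_n(s)\le Ce^{-\gamma n}+C\sum_{a,a'}e^{-\gamma(a+a')}W_{n-a-a'}(s).
\end{equation}
As $M_n(0)=1$, this shows that $\A$ is not empty. Let
\[
\mathcal P(z,s)=P\big(\Phi-z|\omega_0|+\la s,\kappa(\omega_0)\ra\big).
\]
By \eqref{tail}, this convex function is finite, hence continuous, in a neighbourhood of $(0,0)$ independent of $E$. By unique factorisation and \eqref{gibbs}, $\sum_nW_n(s)e^{-zn}\asymp\sum_{k\ge1}e^{k\mathcal P(z,s)}$. So for small real $z$ and $s$,
\begin{equation}\label{series}
\begin{gathered}
\text{each of }\ \sum_nW_n(s)e^{-zn},\quad\sum_nM_n(s)e^{-zn},\quad\sum_nZ_n(s)e^{-zn}\\
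\text{converges if and only if }\mathcal P(z,s)<0 .
\end{gathered}
\end{equation}
Taking $s=0$ gives $\mathcal P(0,0)=0$. Let $\PP$ be the measure of Proposition \ref{quoted} for $\Phi$, extended to $\A^{\Z}$. It satisfies $\PP[\omega_0\ldots\omega_{k-1}]\asymp g(\omega_0\cdots\omega_{k-1})$. With $x_j(\omega)\in M$ the $j$-th state of $x(\omega)$, we define
\[
\nu_E=\frac1{\bar n}\int\sum_{0\le j<|\omega_0|}\delta_{x_j(\omega)}\,d\PP(\omega),\qquad\bar n=\int|\omega_0|\,d\PP .
\]
This is an ergodic $T_E$-invariant probability measure carried by regular orbits.

\begin{proof}[Proof of Theorem \ref{existence}]
(a) Let $x$ be a forward orbit, and let $k>N$. Suppose that for some $n\ge2k+N$ the word of $x[0,n]$ has no renewal time in $[k,2k]$. By {\bf (F1)} there are $a\le k$ and $a'\ge2k$ such that the word of $x[a,a']$ lies in $\B_{a'-a}$. This event has measure at most $C\sum_{a,a'}Z_ae^{-\gamma(a'-a)}\le Ce^{-\gamma k}$. By the Borel--Cantelli lemma, for almost every $x$ and all large $k$, some $t\in[k,2k]$ is a renewal time of $x[0,n]$ for infinitely many $n$. Such a $t$ is a renewal time of $x[0,\infty)$.

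Hence, from its first renewal time $t(x)$ on, the word of almost every $x$ is an infinite product $\omega_0\omega_1\cdots$ of elements of $\A$. By \eqref{upper} and \eqref{mult}, for given $t$ and given letters $w_0,\dots,w_{k-1}$,
\[
\mu\{t(x)=t,\ \omega_i=w_i\text{ for }i<k\}\le CZ_t\,g(w_0\cdots w_{k-1})\le C\,\PP[w_0\ldots w_{k-1}].
\]
So the law of $(\omega_i)_{i\ge0}$ under $\mu$ is absolutely continuous with respect to its law under $\PP$. By Lemma \ref{core}(i), the orbit of $x$ is forward asymptotic to $x(\omega)$, after a shift by $t(x)$, for any choice of the past of $\omega$. Birkhoff's theorem for $\PP$ now shows that $\nu_E$ is a steady state. It also shows that, $\mu$-almost surely, the averages of $\tau$, the averages of $q_1-q_0$ and the frequencies of all words converge to their $\nu_E$-means.

(b) Since $T_0$ is mixing, $\mu(\Gamma\cap T_0^{-n}\Gamma)>0$ for all large $n$. So for $E=0$ two consecutive sets $\W_n$ are nonempty, and they remain nonempty for small $E$. Thus the lengths of the elements of $\A$ have greatest common divisor $1$. By \eqref{tail}, $|\omega_0|$ has an exponential tail. Under these conditions Theorem 3 of \cite{Y99} applies to the one-sided tower of height $|\omega_0|$ over $(\A^{\mathbb N},\PP)$. It gives exponential decay of correlations between functions which are H\"older for the separation time and bounded functions.

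Let $f$ be H\"older on $M$, and define $f_k(\omega,j)=f(x_{j+k}(\omega^\circ))$ on this tower. By Lemma \ref{core}(i), $f_k$ differs from $f(x_{j+k}(\omega))$ by at most $C_fe^{-\gamma_fk}$, and its H\"older norm grows at most exponentially with $k$. Replace both observables in this way, with $k$ a small multiple of the time lag. This proves (b).

(c) By Proposition \ref{deviation}, \eqref{upper} and the Borel--Cantelli lemma, $\liminf_{E\to0}\nu_E(w)\ge\mu_0(w)$ for every word $w$. Summing over the words of a given length, we get $\nu_E(w)\to\mu_0(w)$. Let $w$ have length $2r$ and be safe for $E=0$. By Lemma \ref{compare}, its trajectories for $E=0$ have central states and central flight times within $C\beta^{3r}$ of one another. By compactness, its trajectories for a field $E$ accumulate only on these as $E\to0$. The other words of length $2r$ have $\mu_0$-measure at most $Ce^{-\gamma r}$. Letting $E\to0$ and then $r\to\infty$ proves (c).
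\end{proof}

\section{Proofs of Theorem \ref{ohm} and Corollary \ref{singular}}

\begin{proof}[Proof of Theorem \ref{ohm}(a)]
Let $\mathcal L$ be the transfer operator of $\PP$. By \eqref{tail}, the operators $f\mapsto\mathcal L(e^{-z|\omega_0|+\la s,\kappa(\omega_0)\ra}f)$ on H\"older functions are holomorphic and bounded for $(z,s)$ in a complex ball, uniformly in $E$. The spectral gap of $\mathcal L$ is also uniform. By analytic perturbation theory, $\mathcal P(z,s)$, which is the logarithm of the leading eigenvalue, extends holomorphically to a fixed complex ball, with a fixed bound. We have
\[
\partial_z\mathcal P(0,0)=-\bar n\le-1,\qquad\nabla_s\mathcal P(0,0)=\int\kappa(\omega_0)\,d\PP .
\]
So the equation $\mathcal P(e_E(s),s)=0$ defines a holomorphic function $e_E$ on a complex ball $|s|<s_0$, bounded uniformly in $E$, with
\begin{equation}\label{drift}
e_E(0)=0,\qquad\nabla e_E(0)=\nu_E(q_1-q_0).
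\end{equation}

Decrease $s_0$ if necessary, and let $s$ be real. By \eqref{series}, $e_E(s)$ is the upper exponential growth rate of each of $W_n(s)$, $M_n(s)$ and $Z_n(s)$. By \eqref{gibbs} and \eqref{mult}, $W_n(s)/C$ is supermultiplicative and $CZ_n(s)$ is submultiplicative. Hence
\begin{equation}\label{fekete}
e_E(s)=\sup_n\frac1n\log\frac{W_n(s)}C=\inf_n\frac1n\log\big(CZ_n(s)\big).
\end{equation}
Since $M_{n+1}(s)\asymp M_n(s)$ and $M_{kn}(s)\ge C^{-1}(W_n(s)/C)^k$, the lower growth rate of $M_n(s)$ is also $e_E(s)$. So the limit exists.

The symmetry comes from the finite time identity of \cite{ES}. Equation \eqref{motion} is reversible, and the reversal $\iota$ of a collision preserves $\mu$. The bijection $\iota T_E^n$ changes the sign of $q_n-q_0$ and has Jacobian \eqref{jac}. Changing variables gives $M_n(s)=M_n(-s-(d-1)E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ohm}(b)]
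By the proof of Theorem \ref{existence}(a) and by \eqref{drift}, almost surely
\[
q(t)/t\longrightarrow J(E)=\nabla e_E(0)/\nu_E(\tau).
\]
Differentiating the symmetry at $s=0$ gives $\nabla e_E(0)=-\nabla e_E(-(d-1)E)$. The third derivatives of $e_E$ are bounded near $0$, uniformly in $E$. Therefore
\begin{equation}\label{response}
\nabla e_E(0)=\frac{d-1}2\,\nabla^2e_E(0)\,E+O(|E|^2).
\end{equation}

We claim that $e_E(s)\to e_0(s)$ as $E\to0$, for real $s$. For each $n$, $Z_n(s)$ is upper semicontinuous in $E$. So the infimum in \eqref{fekete} gives $\limsup e_E(s)\le e_0(s)$. For the other inequality, fix $n$. The words which belong to $\W_n$ for $E=0$ still do for small $E$. Their trajectories accumulate on trajectories for $E=0$, and $g$ is continuous. By Lemma \ref{core}(i), the lower limit of $W_n(s)$ as $E\to0$ is at least $C^{-1}$ times its value at $E=0$, with $C$ independent of $n$. The supremum in \eqref{fekete} then gives $\liminf e_E(s)\ge e_0(s)$, and the claim is proved.

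By Montel's theorem and the identity theorem, $\nabla^2e_E(0)\to\nabla^2e_0(0)$. Together with \eqref{response} and Theorem \ref{existence}(c), this gives
\[
J(E)=(d-1)DE+o(|E|),\qquad D:=\frac{\nabla^2e_0(0)}{2\bar\tau}.
\]

It remains to identify $D$. Let $E=0$. Then $\nu_0=\mu$ by ergodicity, and $\kappa(\omega_0)$ has mean zero by \eqref{response}. The spectral gap yields the central limit theorem for $\kappa(\omega_0)$ under $\PP$, with covariance $\Sigma=\nabla_s^2\mathcal P(0,0)=\bar n\nabla^2e_0(0)$. The flow with its Liouville measure is a factor of the suspension over $(\A^{\Z},\PP)$ whose roof is the duration of the block $\omega_0$. This roof has mean $\bar n\bar\tau$. It is H\"older and has an exponential tail, so it also satisfies the central limit theorem. The integral of the velocity along the block is $\kappa(\omega_0)$ plus a bounded coboundary. By \cite{MT}, when the roof is square integrable, the observable is bounded, and both the roof and the integrated observable satisfy the central limit theorem, so does the flow, with the variance divided by the mean roof. The limiting covariance of $(q(t)-q(0))/\sqrt t$ is thus $\Sigma/(\bar n\bar\tau)=2D$.

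Suppose finally that $\la s,\Sigma s\ra=0$ for some $s\ne0$. As usual for an operator with a spectral gap, $\la s,\kappa(\omega_0)\ra$ is then the coboundary of a H\"older function. Evaluating it at constant sequences gives $\la s,\kappa(w)\ra=0$ for all $w\in\A$. The vectors $\kappa(w)$ lie in $\Z^d$, because $w$ begins and ends with $u$. So they generate a subgroup $H$ of rank less than $d$, and $H+2\Z^d\ne\Z^d$. Almost every orbit has renewal times, and the scatterers which it meets at these times differ by elements of $H$. Their common class modulo $H+2\Z^d$ is an invariant function for the table $\R^d/2\Z^d$. It is not constant, since translations by $\Z^d$ permute its values transitively. This contradicts {\bf (H3)}, so $D$ is positive definite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{singular}]
By Theorem \ref{ohm}(b), $\la E,J(E)\ra>0$ for small $E\ne0$. The measure $\nu_E$ is ergodic, and $T_E$ is invertible and nonsingular. So $\nu_E$ is either singular or absolutely continuous. Suppose that it has a density $h$. By invariance and \eqref{jac},
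\[
\log h(T_E^nx)-\log h(x)=(d-1)\la E,q_n-q_0\ra\qquad\nu_E\text{-almost surely}.
\]
The right-hand side tends to $+\infty$. By Poincar\'e recurrence, the left-hand side is bounded along a subsequence. This is a contradiction.
\end{proof}

\section{Questions and perspectives}

Hypothesis {\bf (H3)} enters only after Proposition \ref{pressure}, which holds for every table satisfying {\bf (H1)} and {\bf (H2)}. For balls and other algebraic scatterers our theorems are unconditional. For other scatterers they reduce Ohm's law to a qualitative property of the table without field.

The field is assumed small in several estimates. The scatterers remain strictly convex for the conformal metric as long as $K+\la E,\n\ra>0$, which is the condition of \cite{Woj}. We do not know whether, in this whole range and with finite horizon, finitely many physical measures attract almost every orbit. It would also be interesting to quantify the error in Ohm's law. By \eqref{response}, this amounts to a modulus of continuity at $E=0$ for $\nabla^2e_E(0)$ and $\nu_E(\tau)$.

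Finally, \cite{CELS} also allow a magnetic field. Lemma \ref{compare} relies on nonpositive curvature, which a magnetic field destroys, so the Hall conductivity in dimension three is not covered here. Neither is an infinite horizon, for which the alphabet is infinite and the first step of Proposition \ref{pressure} fails.

\defcitealias{Expl}{arXiv:2612.15017}
\end{document}
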